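\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{knownthm}{Theorem}
\renewcommand{\theknownthm}{\Alph{knownthm}}
\newtheorem{knownlem}{Lemma}
\renewcommand{\theknownlem}{\Alph{knownlem}}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1:}}

\begin{document}
\title[Bounded height and relative Thue equations]{On bounded height and families of relative Thue equations with several parameters}
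\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $b$ be an algebraic point on a fixed $N$-dimensional subvariety of a torus, and let $\phi$ be a homomorphism of tori with exponents at most $m$. Suppose that $\phi(b)$ lies on a subvariety $V$ of bounded degree, which may vary with $b$. Outside a necessary exceptional locus, we prove the effective inequality
\[
	h(\phi(b)) \leq \eps m h(b) + C\,(m + h(b) + h(V)),
\]
with no restriction on the degree of $b$. This extends the bounded height theorem of Amoroso, Masser and Zannier from pencils to families with any number of parameters. Moreover, we obtain height bounds for split Thue and norm form equations with several parameters that do not depend on the number field. Over imaginary quadratic fields they are polynomial bounds for all solutions.
\end{abstract}

\maketitle

\section{Introduction}

Thue \cite{Thue} showed in 1909 that an irreducible binary form of degree at least $3$ represents a given nonzero integer only finitely often. The systematic study of parametrized families of such equations began with the work of Thomas \cite{Thomas1990} on the simplest cubic forms. Soon afterwards, Thomas \cite{Thomas1993} turned to the \emph{split forms}
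\begin{equation}\label{eq:split}
	(X-a_1Y)\cdots(X-a_nY) \pm Y^n,
\end{equation}
where the $a_j$ are polynomials in one parameter. These were studied further by Halter-Koch et al.\ \cite{HLPT}. Heuberger and Tichy \cite{HT} allowed several parameters, under conditions on the degrees and leading parts of the polynomials.

Less is known about relative Thue equations, where parameters and solutions lie in a number field. Using the hypergeometric method, Heuberger \cite{Heuberger} solved the simplest cubic family over imaginary quadratic fields. Earp-Lynch et al.\ \cite{EFGVW} solved
\[
	|X^4 - tX^3Y - 6X^2Y^2 + tXY^3 + Y^4| \leq 1
\]
for imaginary quadratic integers $t$ with $|t|\geq 100$. These results have two restrictions in common: there is one parameter, and the field is imaginary quadratic.

For one parameter, there is a general principle in which the field plays no role. The families above carry explicit parametric units, and a solution leads to a product of such units that lies on a line in a torus. Amoroso, Masser and Zannier \cite[Theorem 1.2]{AMZ17} proved the following. A group is called \emph{constant-free} if the only constants in its image under any nontrivial character are roots of unity.

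\begin{knownthm}\label{thm:AMZ}
Let $\mathbb F$ be the function field of a curve over $\Qb$. Let $\Gamma\subset\Gm^r(\mathbb F)$ be a finitely generated constant-free group, and let $V\subset\Gm^r$ be a subvariety over $\mathbb F$. Then the points $P$ of the curve with $\gamma(P)\in V_P$ for some $\gamma\in\Gamma\setminus V$ have bounded height.
\end{knownthm}

They applied it to one-parameter norm form equations in \cite{AMZ21,AMZ26}. In this paper we replace the curve by a variety of any dimension (see Theorem~\ref{thm:main} and Corollary~\ref{cor:bh}). We then apply the result to the forms \eqref{eq:split} with up to $n-2$ independent parameters (see Theorem~\ref{thm:thue} and Corollary~\ref{cor:imag}).

Habegger's Bounded Height Theorem \cite{Habegger09} does not apply to such problems, because the relevant varieties are degenerate (see \cite[Section 2.2]{AMZ17}). For related work on curves in abelian varieties, see \cite{BDK}. Proofs of Vojta's conjecture have recently been announced, including an effective form (see \cite{OpenAI} and the references in \cite{Eff}). We do not use them. Statements in bounded degree, such as Corollary~\ref{cor:imag}, should also be accessible from that direction. Our other three results involve neither the degree nor the discriminant of a number field.

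Our proof uses Thue's method with Wronskians, as in \cite{AMZ17}, and its overall shape is that of a Vojta inequality \cite{Faltings,Remond}. The use of tropical geometry and of Ax's theorem to handle real exponents comes from Habegger \cite{Habegger08,Habegger09}. The main new ingredient is a count of monomials that is uniform in all exponent matrices, including those close to a degenerate one (Lemma~\ref{lem:count}).

\section{Results and outline of the paper}

All varieties are defined over $\Qb$ and may be reducible. All constants are effectively computable. We write $h$ for the absolute logarithmic height, and for a tuple $y$ we put $h(y)=\sum_i h(y_i)$. The height of a polynomial is the projective height of its coefficients. A variety has \emph{type} $(D,H)$ if it is the zero set of polynomials of degree at most $D$ and height at most $H$.

We identify a homomorphism $\phi\colon\Gm^s\to\Gm^r$ with its integer $r\times s$ matrix. For vectors and matrices, $|\cdot|$ is the maximum norm. For $V\subset\Gm^r$ let us set
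\[
	V^{(N)} := \{x\in V : x \text{ is isolated in } V\cap xT \text{ for every subtorus } T \text{ with } \dim T\leq N\}.
\]
Thus $V^{(1)}$ is the complement of the positive-dimensional cosets contained in $V$. If $V$ is irreducible and $\dim V+N\leq r$, then $V^{(N)}$ contains the non-anomalous set $V^{\mathrm{oa}}$ of \cite{BMZ}.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $r,s,N,D$ be positive integers and let $\eps>0$. There is a constant $C$ with the following property. Let $m\geq1$ be an integer and let $H\geq 1$. Let $B\subset\Gm^s$ have dimension at most $N$ and type $(D,H)$, let $V\subset\Gm^r$ have type $(D,mH)$, and let $\phi\colon\Gm^s\to\Gm^r$ satisfy $|\phi|\leq m$. If $b\in B$ and $\phi(b)\in V^{(N)}$, then
\begin{equation}\label{eq:main}
	h(\phi(b)) \leq \eps m h(b) + C\,(mH+h(b)).
\end{equation}
\end{thm}

\begin{rem}
The restriction to $V^{(N)}$ is necessary. Suppose that a curve in $V$ lies in a coset $gT$ of dimension at most $N$. Take $B=\{g\}\times T$ and $\phi(g,t)=gt^m$. Every point $x$ of the curve is of the form $\phi(b)$ with $h(b)\leq h(x)/m+O(1)$. Hence \eqref{eq:main} fails for small $\eps$, large $m$ and $h(x)\to\infty$.
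\end{rem}

The next statement is the analogue of Theorem~\ref{thm:AMZ} for $N$ parameters.

\begin{cor}\label{cor:bh}
Let $B\subset\Gm^s$ have dimension $N\geq1$, let $(V_b)_{b\in B}$ be the fibres of a closed subset of $\Gm^r\times B$, and let $\eta>0$. There is a constant $C$ with the following property. Suppose that $|\phi|=m\geq C$ and that $\phi$ has an $N\times N$ minor of absolute value at least $\eta m^N$. Then every $b\in B^{(s-N)}$ with $\phi(b)\in V_b^{(N)}$ satisfies $h(b)\leq C$.
\end{cor}

Let $\Gamma$ be a group of homomorphisms such that every nonzero element of $\Gamma\otimes\R$ has rank at least $N$. By compactness, all nonzero $\phi\in\Gamma$ satisfy the condition on the minor with the same $\eta$. For $N=1$ this condition is automatic, and we recover the essential case of Theorem~\ref{thm:AMZ}.

Now we turn to Thue and norm form equations. Let $a_1=0,a_2,\dots,a_n$ be algebraic integers, put $a=(a_2,\dots,a_n)$, let $\mu$ be a root of unity, and write
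\[
	f(X) = \prod_{j=1}^n (X-a_j)+\mu = \prod_{i=1}^n (X-\alpha_i).
\]
The numbers $\alpha_i-a_j$ are units. We call $a$ \emph{separated} if all conjugates of all $a_i-a_j$, $i\neq j$, have absolute value at least $1$. The next theorem bounds a solution in terms of its distance from the group of parametric units, in all number fields at once.

\begin{thm}\label{thm:thue}
Let $\ell\geq2$, $N,D\geq1$ and $n>(N+1)(\ell-1)$. There are constants $\delta,C>0$, depending only on $n$ and $D$, with the following property. Let $a$ be separated with $h(a)\geq C$, and assume that $a$ lies on a variety of dimension at most $N$ and type $(D,\delta h(a))$. If $g\in\Qb[X]$ has degree less than $\ell$ and
\[
	g(\alpha_i) = u_i\prod_{j=1}^n(\alpha_i-a_j)^{e_j} \qquad (1\leq i\leq n)
\]
with $e_j\in\Z$ and $u_i\in\Qb^\times$, then
\[
	h(g)\leq C\,\bigl(h(a)+h(u_1:\dots:u_n)\bigr).
\]
\end{thm}

Over imaginary quadratic fields, every solution is close to the parametric units.

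\begin{cor}\label{cor:imag}
Let $\ell,N,D,n$ be as in Theorem~\ref{thm:thue}. There are constants $\delta,C>0$, depending only on $n$ and $D$, with the following property. Let $\cO$ be the ring of integers of any imaginary quadratic field, let $\mu\in\cO^\times$, and let $a_1=0,a_2,\dots,a_n\in\cO$ be distinct with $A=\max|a_j|\geq C$. Assume that $a$ lies on a variety of dimension at most $N$ and type $(D,\delta\log A)$. Then all $x_0,\dots,x_{\ell-1}\in\cO$ with
\[
	M:=\prod_{i=1}^n\bigl(x_0+x_1\alpha_i+\dots+x_{\ell-1}\alpha_i^{\ell-1}\bigr)\neq0
\]
satisfy $\max|x_j|\leq (A|M|)^C$.
\end{cor}

For $\ell=2$ we may take $N=n-2$. Thus the solutions of the Thue equations and inequalities attached to \eqref{eq:split} are polynomially bounded as soon as the $a_j$ satisfy any one fixed polynomial relation. No condition on the relative sizes of the parameters is needed. The case $n=5$, $N=1$, $\ell\leq 3$ covers the split quintic family that was left open in \cite[Section 2]{AMZ26}. Let us point out that we bound the solutions but do not list them, and that the family with $n-1$ free parameters is not covered.

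Table~\ref{tab} shows how the proofs are organized.

\begin{table}[h]
\caption{Overview of the paper}\label{tab}
\begin{tabular}{cl}
\hline
Section & goal\\ \hline
\ref{sec:tools} & Collect known tools.\\
\ref{sec:mult} & Show that a zero of high multiplicity satisfies a relation of small height.\\
\ref{sec:count} & Count monomials on $V\times B$, uniformly in $\phi$.\\
\ref{sec:proof} & Prove Theorem~\ref{thm:main}.\\
\ref{sec:bh} & Prove Corollary~\ref{cor:bh}.\\
\ref{sec:thue} & Prove Theorem~\ref{thm:thue} and Corollary~\ref{cor:imag}.\\ \hline
\end{tabular}
\end{table}

\section{Known tools}\label{sec:tools}

We freely use the elementary height estimates of \cite[Chapter 1]{BG}, in particular Gelfond's inequality for the factors of a polynomial. The first lemma is a standard consequence of the arithmetic B\'ezout theorem \cite{BGS,Philippon}.

\begin{knownlem}\label{lem:bezout}
Let $Z\subset\Gm^l$ have type $(D,H)$ with $H\geq1$. Then the irreducible components of $Z$, and the closures of their coordinate projections, have degree at most $c$ and type $(c,cH)$, where $c=c(l,D)$.
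\end{knownlem}

The next lemma follows from Zhang's theorem on successive minima, see \cite[Lemme 4.7]{DP}.

\begin{knownlem}[Absolute Siegel lemma]\label{lem:siegel}
A system of $M$ homogeneous linear equations over $\Qb$ in $M'\geq2M$ unknowns, each of height at most $L$, has a nonzero solution of projective height at most $L+\log M'+1$.
\end{knownlem}

\begin{knownlem}[Chardin \cite{Chardin}]\label{lem:hilbert}
On an irreducible projective variety of dimension $p$ and degree $\Delta$, the forms of degree $L$ span a space of dimension at most $\Delta\binom{L+p}{p}$.
\end{knownlem}

\begin{knownlem}[Ax \cite{Ax}]\label{lem:ax}
If $z_1,\dots,z_\rho\in\zeta\C[[\zeta]]$ are linearly independent over $\Q$ and $\rho\geq1$, then $\C(z_1,\dots,z_\rho,e^{z_1},\dots,e^{z_\rho})$ has transcendence degree at least $\rho+1$ over $\C$.
\end{knownlem}

Finally, we recall some tropical geometry from \cite{MS}. Let $Z\subset\Gm^l$ be irreducible of dimension $p\geq1$. Its tropicalization is a rational fan in $\R^l$ of pure dimension $p$, with positive integer multiplicities on the maximal cones. If $w$ lies in the fan, then no Laurent polynomial vanishing on $Z$ has a unique term $z^k$ with minimal $w\cdot k$. Tropicalization commutes with products and with homomorphisms.

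For each rational $p$-dimensional subspace of $\R^l$ we fix a $p\times l$ matrix $\tau$ whose rows form a basis of its integer points. Let $\cT(Z)$ be the set of matrices that belong to the spans of the maximal cones. The degree of a non-dominant map is understood to be $0$.

\begin{knownlem}[Sturmfels and Tevelev {\cite[Theorem 1.1]{ST}}]\label{lem:ST}
Let $k_1,\dots,k_p\in\Z^l$. The degree of $(z^{k_1},\dots,z^{k_p})\colon Z\to\Gm^p$ is the sum of the numbers $|\det(\tau k_1,\dots,\tau k_p)|$, counted with multiplicity, over the maximal cones whose image in $\R^p$ contains a fixed generic point.
\end{knownlem}

\section{Zeros of high multiplicity}\label{sec:mult}

The following lemma is in essence the one-factor case of Faltings's product theorem \cite{Faltings}. We include a direct proof.

\begin{lem}\label{lem:mult}
Let $\eta>0$ and $L,H\geq1$. Let $Q\in\Qb[T_1,\dots,T_p]$ be nonzero, of degree at most $L$ and height at most $LH$. If $Q$ vanishes at $t\in\Qb^p$ to order at least $\eta L$, then some nonzero polynomial of degree at most $c$ and height at most $cH$ vanishes at $t$, where $c=c(p,\eta)$.
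\end{lem}

\begin{proof}
We use induction on $p$. Let $\mu\geq\eta L$ be the order. By Gelfond's inequality we may discard the factors of $Q$ that do not vanish at $t$. If an irreducible factor has exponent at least $\mu/2$, then it has degree $\ll1$ and height $\ll H$, and we are done. This always happens for $p=1$. From now on, assume that all exponents are less than $\mu/2$.

We substitute $T_i\mapsto T_i+\xi_iT_p$ for $i<p$, with suitable roots of unity $\xi_i$. Writing $t=(t',t_p)$, we may then assume that $Q$ is monic in $T_p$ and that $Q(t',T_p)$ has order exactly $\mu$ at $t_p$. An irreducible factor of $Q$ with exponent $e$ does not divide $\partial_p^eQ$. Therefore
\[
	Q_1=\sum_{0\leq i<\mu/2}\frac{\xi^i}{i!}\,\partial_p^iQ
\]
is coprime to $Q$ for some root of unity $\xi$. Note that $Q_1$ has order at least $\mu/2$ at $t$. The resultant $R$ of $Q$ and $Q_1$ with respect to $T_p$ is nonzero, of degree $\ll L^2$ and height $\ll L^2H$.

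Now restrict $(T_1,\dots,T_{p-1})$ to any line $t'+\zeta w$. By the Newton polygon, $\mu$ of the roots $\rho$ of $Q$ satisfy $\ord_\zeta(\rho-t_p)\geq1$, and the others are integral. Since $R$ is the product of the values of $Q_1$ at the roots, $R$ has order at least $\mu^2/2\gg L^2$ at $t'$. We apply the induction hypothesis to $R$ and undo the substitution.
\end{proof}

\section{Counting monomials}\label{sec:count}

In this section, implied constants depend only on $D$ and on the dimensions of the ambient tori.

\begin{lem}\label{lem:trop}
Let $Z\subset\Gm^l$ be irreducible of dimension $p\geq1$ and degree at most $D$. Then $\cT(Z)$ lies in a finite set that depends only on $l$ and $D$. Moreover:
\begin{enumerate}
\item[(i)] For $\tau\in\cT(Z)$, monomials $z^k$ with distinct $\tau k$ are linearly independent on $Z$.
\item[(ii)] The degree of $(z^{k_1},\dots,z^{k_p})$ on $Z$ is $\ll\max_{\tau\in\cT(Z)}|\det(\tau k_1,\dots,\tau k_p)|$.
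\end{enumerate}
\end{lem}

\begin{proof}
Coordinate projections have degree at most $D$ on $Z$. By Lemma~\ref{lem:ST}, all multiplicities and all maximal minors of each $\tau\in\cT(Z)$ are therefore at most $D$. This gives the first claim. It also gives (ii), since each span contributes at most once to the sum in Lemma~\ref{lem:ST}. For (i), note that a generic point $w$ of the cone gives the monomials distinct weights $w\cdot k$.
\end{proof}

Next, we show that the definition of $V^{(N)}$ implies transversality to all real subspaces.

\begin{lem}\label{lem:trans}
Let $V\subset\Gm^r$ be irreducible of dimension $v\geq1$ and degree at most $D$, and assume that $V^{(N)}$ contains a smooth point $x$ of $V$. Then for every subspace $\Lambda\subset\R^r$ of codimension at most $N$ there is $\sigma\in\cT(V)$ such that the image under $\sigma$ of the unit ball of $\Lambda$ contains a ball of radius $\gg1$ around $0\in\R^v$.
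\end{lem}

\begin{proof}
Fix an embedding $\Qb\subset\C$. Near $x$, consider the holomorphic map $\mathcal L$ on $V(\C)$ that sends $y$ to the linear form $\lambda\mapsto\lambda\cdot\log(y/x)$ on $\Lambda$.

We claim that $x$ is isolated in its fibre. Otherwise the fibre contains a nonconstant germ $y=x\exp z(\zeta)$, where $z$ takes values in a linear space of dimension at most $N$. Let $Z\subset V$ be the Zariski closure of the germ. Let $xT$ be the smallest coset containing $Z$, and put $\rho=\dim T$. Then $\rho$ is the $\Q$-rank of the coordinates of $z$, so Lemma~\ref{lem:ax} yields $\rho+1\leq N+\dim Z$. Choose a subtorus $T'\subset T$ of dimension $\min\{\rho,N\}$. Every component of $Z\cap xT'$ has dimension at least $\dim Z+\dim T'-\rho\geq1$. This contradicts $x\in V^{(N)}$.

Thus $\mathcal L$ is finite near $x$ and has rank $v$ at some nearby point $y_0$. Choose $\lambda_1,\dots,\lambda_v\in\Lambda$ such that $y\mapsto(\lambda_i\cdot\log(y/y_0))_i$ is biholomorphic near $y_0$. For large $q$, choose $k_i\in\Z^r$ with $|k_i-q\lambda_i|\leq1$. Then $y\mapsto(q^{-1}k_i\cdot\log(y/y_0))_i$ is biholomorphic on a fixed neighbourhood of $y_0$, and its image contains a fixed ball around $0$. This ball contains at least $c'q^v$ points of $(2\pi\sqrt{-1}/q)\Z^v$, where $c'>0$ is independent of $q$. Hence $(y^{k_1},\dots,y^{k_v})$ has degree at least $c'q^v$ on $V$. Letting $q\to\infty$ in Lemma~\ref{lem:trop}(ii), we find $\sigma\in\cT(V)$ with $\sigma\Lambda=\R^v$.

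Finally, there are only finitely many possibilities for the set $\cT(V)$. For each of them, compactness of the Grassmannians gives a uniform radius, which can be computed by real quantifier elimination.
\end{proof}

We write $X$ and $Y$ for the coordinates on $\Gm^r$ and $\Gm^s$. The next lemma will provide the auxiliary polynomial.

\begin{lem}\label{lem:count}
Let $V$ be as in Lemma~\ref{lem:trans}, and let $B\subset\Gm^s$ be irreducible of degree at most $D$ and dimension $p$, where $1\leq p\leq N$. For $0<\delta<1$ there is a positive integer $d=d(r,s,D,\delta)$ such that the following holds for all $m\geq d/\delta$ and $|\phi|\leq m$. There is a nonempty set $\cM$ of monomials
\begin{equation}\label{eq:monomials}
	\bigl(X/\phi(Y)\bigr)^{\nu}\,Y^k,\qquad |\nu|\leq d,\quad 0\leq k_i\leq\delta m,
\end{equation}
which are linearly independent on $V\times B$, such that the products $X^{\nu'}\omega$ with $|\nu'|\leq d$ and $\omega\in\cM$ span a space of dimension at most $\frac d2\,\#\cM$ on $V\times B$.
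\end{lem}

\begin{proof}
Let $d$ be arbitrary for now. Let $\phi_1,\dots,\phi_r$ be the rows of $\phi$, and choose $\psi_i\in\Z^s$ with $|\psi_i-d\phi_i/m|\leq1$. Let $\Omega\geq1$ be the maximum of $|\det(\tau k_1,\dots,\tau k_p)|$, where $\tau\in\cT(B)$ and the $k_j$ run through $\psi_1,\dots,\psi_r$ and the standard basis vectors of $\Z^s$. We prove an upper and a lower bound, both in terms of $\Omega$.

\step{1} The products in question have the shape $X^{\nu''}Y^{k'}$ with $|\nu''|\leq2d$ and $k'=k-\sum\nu_i\phi_i$. By Lemma~\ref{lem:hilbert}, the $X^{\nu''}$ span a space of dimension $\ll d^v$ on $V$.

Rounding $-m\nu_i/d$ to an integer $n_i$, we can write $k'=\sum n_i\psi_i+k''$ with $|n_i|,|k''|\ll m$. Thus $Y^{k'}$ is a Laurent monomial with exponents $\ll m$ in the functions $Y^{\psi_1},\dots,Y^{\psi_r},Y_1,\dots,Y_s$. These functions embed $B$ in $(\mathbb P^1)^{r+s}$. The degree of the image in the Segre embedding is $p!$ times the sum of the degrees of its projections to $p$ factors. By Lemma~\ref{lem:trop}(ii) this is $\ll\Omega$. Using Lemma~\ref{lem:hilbert} again, we see that the products span a space of dimension
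\begin{equation}\label{eq:upper}
	\ll d^v\,\Omega\,m^p.
\end{equation}

\step{2} Fix $\tau$ attaining $\Omega$. The kernel $\Lambda$ of $\nu\mapsto\tau\sum\nu_i\phi_i$ in $\R^r$ has codimension at most $p\leq N$. Take $\sigma$ from Lemma~\ref{lem:trans} and define
\[
	\Theta\colon\R^r\times\R^s\to\R^v\times\R^p,\qquad
	\Theta(\nu,k)=\Bigl(\sigma\nu,\ \tau\bigl(k-\textstyle\sum\nu_i\phi_i\bigr)\Bigr).
\]
Let $K$ be the image of the real box $|\nu|\leq d$, $|k|\leq m$. This set is convex and symmetric. By the choice of $\sigma$, it contains a ball of radius $\gg d$ in $\R^v\times\{0\}$. Its projection to $\R^p$ contains $m\tau k$ for each standard basis vector $k$. It also contains each $m\tau\psi_i$, because $|m\psi_i-d\phi_i|\leq m$. Hence $K$ has volume $\gg d^v\Omega m^p$.

Let $S$ be the image under $\Theta$ of the integer points $(\nu,k)$ in \eqref{eq:monomials}. Take any real point $(\nu,k)$ of the box. Round $\nu$ to an integer vector $\nu^*$ with $|\nu^*|\leq d$, and put $k^*=k-\sum(\nu_i-\nu^*_i)\phi_i$. Then $\Theta(\nu,k)-\Theta(\nu^*,k^*)$ is bounded and $|k^*|\leq(r+1)m$. The cube containing $k^*$ is covered by $\ll\delta^{-s}$ translates of $[0,\delta m]^s$. Therefore $K$ is covered by $\ll\delta^{-s}\#S$ balls of bounded radius, and
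\begin{equation}\label{eq:lower}
	\#S\gg\delta^sd^v\,\Omega\,m^p.
\end{equation}

We form $\cM$ by choosing one monomial \eqref{eq:monomials} for each element of $S$. These are linearly independent by Lemma~\ref{lem:trop}(i), applied to $V\times B$ and the product of the two cones. By \eqref{eq:upper} and \eqref{eq:lower}, it suffices to take for $d$ a large multiple of $\delta^{-s}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (height inequality)}\label{sec:proof}

Put $x=\phi(b)$, $p=\dim B$ and $v=\dim V$. We use induction on $p+v$, for all $D$ simultaneously. By Lemma~\ref{lem:bezout} we may enlarge $D$ and $H$ and assume that $B$ and $V$ are irreducible of degree at most $D$. If $p=0$ or $v=0$, then $h(x)\ll mH$. So let $p,v\geq1$.

We fix a small $\delta>0$, to be chosen at the end, and take $d$ from Lemma~\ref{lem:count}. Constants in $\ll$ depend only on $r,s,D$, while constants in $O(\cdot)$ may also depend on $\delta$. Since $h(x)\leq rmh(b)$, we may assume that $m$ is large in terms of $r,s,D,\delta$.

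\step{1} We reduce to generic points. Let $c_*$ be a constant, depending on $r,s,D,\delta$, that exceeds the constants arising below. Suppose that a polynomial of degree at most $c_*$ and height at most $c_*H$ vanishes at $b$, but not on $B$. Then we add it to the equations of $B$ and apply the induction hypothesis. We argue in the same way for $V$, noting that $x$ stays in $V^{(N)}$ when $V$ shrinks. Thus we may assume:
\begin{itemize}
\item[(G1)] A polynomial of degree $O(1)$ and height $O(H)$ that vanishes at $b$ vanishes on $B$.
\item[(G2)] A polynomial of degree $O(1)$ and height $O(mH)$ that vanishes at $x$ vanishes on $V$.
\end{itemize}

Choose $p$ coordinates $T=(T_1,\dots,T_p)$ among the $Y_i$ that are algebraically independent on $B$, and let $t$ be their values at $b$. By Lemma~\ref{lem:bezout}, each $Y_i$ satisfies on $B$ an irreducible equation $G_i(T,Y_i)=0$ of degree $\ll1$ and height $\ll H$. We normalize one coefficient of $G_i$ to be $1$. By (G1), the polynomial $\Delta=\prod_i\partial G_i/\partial Y_i$ does not vanish at $b$. Hence $B$ is smooth at $b$, with local coordinates $\zeta=T-t$.

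Moreover, by specializing $T$ to roots of unity we see that the points of height $\ll H$ are Zariski dense in $B$. In the same way, $V$ is smooth at $x$, and the points of height $\ll mH$ are dense in $V$. We call all these points \emph{small}.

\step{2} We construct an identity. Take $\cM$ from Lemma~\ref{lem:count}. We look for linear combinations $\rho_0,\dots,\rho_d$ of the monomials in $\cM$ such that
\begin{equation}\label{eq:identity}
	\sum_{j=0}^d\rho_j(X,Y)\,X_1^j=0\qquad\text{on }V\times B.
\end{equation}
There are $(d+1)\#\cM$ unknowns. Since small points are dense, \eqref{eq:identity} is equivalent to its validity at a suitable set of at most $\frac d2\#\cM$ pairs of small points. Each such pair gives a linear equation of height $O(mH)$. By Lemma~\ref{lem:siegel} there is a nonzero solution of projective height $O(mH)$, and we normalize one of its entries to be $1$.

As $\cM$ is linearly independent, one of the $\rho_j$, say $\rho$, does not vanish on $V\times B$. Choose a small point $b'\in B$ such that $\rho(X,b')$ does not vanish on $V$. This Laurent polynomial has degree $O(1)$ and height $O(mH)$, so $\rho(x,b')\neq0$ by (G2). In particular, $\rho(x,Y)$ does not vanish identically on $B$.

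\step{3} We show that
\begin{equation}\label{eq:order}
	\ord_b\rho(x,Y)\leq2\delta m.
\end{equation}
Let us call a polynomial \emph{controlled} if its degree is $O(m)$ and its coefficients, together with $1$, have projective height $O(mH)$. After multiplication by a monomial in $Y$, we have $\rho(x,Y)=\sum_{|\nu|\leq d}x^\nu f_\nu(Y)$ with controlled polynomials $f_\nu$.

Choose among the $f_\nu$ a basis of their span on $B$. It has $M=O(1)$ elements. Some generalized Wronskian $W$ of this basis, with derivatives in $T$ of order less than $M$, is nonzero. Replacing a suitable basis element by $\rho(x,Y)$ multiplies $W$ by a nonzero constant. Hence
\[
	\ord_b\rho(x,Y)\leq\ord_bW+M.
\]
Implicit differentiation gives $W=U/\Delta^{e}$, where $e=O(1)$ and $U(Y)$ is controlled. In particular, $\ord_bW=\ord_bU$.

Let $g(T)$ be the product of the leading coefficients of the $G_i$ with respect to $Y_i$. On the monomial basis of the algebra $\Qb(T)[Y]/(G_1,\dots,G_s)$, multiplication by $gY_i$ has polynomial entries of degree $\ll1$ and height $\ll H$. Thus multiplication by $g^{\deg U}U$ has controlled entries, and its characteristic polynomial has controlled coefficients in $\Qb[T]$. Let $Q(T)$ be the lowest nonzero coefficient. The coordinate ring of $B$ is a domain in which $g^{\deg U}U\neq0$. By the Cayley--Hamilton theorem, $U$ therefore divides $Q$ in this ring, and $\ord_bU\leq\ord_tQ$.

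If $\ord_tQ\geq\delta m$, then Lemma~\ref{lem:mult} yields a nonzero polynomial in $T$ of degree $O(1)$ and height $O(H)$ that vanishes at $t$. This contradicts (G1). As $m$ is large, \eqref{eq:order} follows.

\step{4} We estimate Taylor coefficients. For a multi-index $\mathbf j$ let $\|\mathbf j\|$ be the sum of its entries. Near $b$, write $Y_i=b_i(1+w_i)$ with power series $w_i$ in $\zeta$ without constant term. Dividing the equation $G_i(t+\zeta,b_i(1+w_i))=0$ by the coefficient of $w_i$, we get
\[
	w_i=\sum_{2\|\mathbf j\|+l\geq2}\gamma_{i,\mathbf j,l}\,\zeta^{\mathbf j}w_i^l .
\]
The sum has boundedly many terms, and the tuple $\gamma$ of all its coefficients satisfies $h(\gamma)\ll h(b)+H$. By induction, the coefficient of $\zeta^{\mathbf j}$ in $w_i$ is a polynomial in $\gamma$ of degree less than $2\|\mathbf j\|$, with nonnegative integer coefficients. The sum of these coefficients is $e^{O(\|\mathbf j\|)}$, because the solution for $\gamma=(1,\dots,1)$ converges near $0$.

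Since $x=\phi(b)$, at $X=x$ a monomial \eqref{eq:monomials} becomes
\[
	b^k\prod_{i=1}^s(1+w_i)^{K_i},\qquad K_i\in\Z,\quad K_i=O(m).
\]
If $\|\mathbf j\|\leq2\delta m$, its coefficient of $\zeta^{\mathbf j}$ is $b^k$ times an integer polynomial in $\gamma$ of degree at most $4\delta m$ and length $e^{O(m)}$.

By \eqref{eq:order} we can choose $\mathbf j$ with $\|\mathbf j\|\leq2\delta m$ such that $\zeta^{\mathbf j}$ occurs in $\rho(x,Y)$. Let $c_j$ be the coefficient of $\zeta^{\mathbf j}$ in $\rho_j(x,Y)$. Then $P(Z)=\sum_jc_jZ^j$ is nonzero, and $P(x_1)=0$ by \eqref{eq:identity}. Therefore
\[
	h(x_1)\leq h(P)+\log2\leq\delta mh(b)+4\delta mh(\gamma)+O(mH)\leq c'\delta mh(b)+O(mH),
\]
where $c'$ depends only on $r,s,D$. The same bound holds for $x_2,\dots,x_r$. Choosing $\delta<\min\{1,\eps/(rc')\}$ completes the proof of Theorem~\ref{thm:main}.
\qed

\section{Proof of Corollary \ref{cor:bh} (bounded height)}\label{sec:bh}

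Here implied constants depend on $B$, the family $(V_b)$ and $\eta$. We first need the lower bound
\begin{equation}\label{eq:habegger}
	h(b)\leq c_1\bigl(1+h(\phi(b))/m\bigr)\qquad\text{for }b\in B^{(s-N)}.
\end{equation}
Inequalities of this kind are due to Habegger \cite{Habegger09}. We deduce the version we need from Theorem~\ref{thm:main}.

Write $b=(b',b'')$, where $b'$ consists of the $N$ coordinates that belong to the large minor $P$. In additive notation in $\Qb^\times\otimes\Q$, the corresponding $N$ coordinates of $\phi(b)$ are $y=Pb'+Qb''$. We have $|P^{-1}|\ll1/m$ and $|P^{-1}Q|\ll1$. For $s=N$ this already gives \eqref{eq:habegger}.

For $s>N$, let $q$ be a positive integer and choose an integer matrix $R$ with $|R+qP^{-1}Q|\leq1$. Let $z$ be a $q$-th root of $b''$, and put $\phi'(z)=(z^R,z^q)$ and $u=b/\phi'(z)$. Then $|\phi'|\leq m':=c_2q$ for an integer $c_2\ll1$, and
\[
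	h(z)\leq h(b)/q,\qquad h(u)\ll h(\phi(b))/m+h(b)/q.
\]
We apply Theorem~\ref{thm:main} to the point $z\in\Gm^{s-N}$, the map $\phi'$ and the variety $u^{-1}B$. Here $s-N$ takes the place of $N$, and we use $\eps=1/(4c_2)$ and $H\ll1+h(u)/q$. This gives
\[
	h(b)\leq h(\phi'(z))+h(u)\leq\tfrac14h(b)+c_3\bigl(q+h(\phi(b))/m+h(b)/q\bigr),
\]
with $c_3$ independent of $q$. Choosing $q=\lceil4c_3\rceil$ proves \eqref{eq:habegger}.

Now we apply Theorem~\ref{thm:main} to $b$, $\phi$ and $V_b$, with $\eps=1/(2c_1)$ and $H\ll1+h(b)/m$. Together with \eqref{eq:habegger} we obtain
\[
	h(b)\leq\tfrac12h(b)+c_4\bigl(1+h(b)/m\bigr).
\]
For $m\geq4c_4$ it follows that $h(b)\leq4c_4$.
\qed

\section{Proof of Theorem \ref{thm:thue} and Corollary \ref{cor:imag}}\label{sec:thue}

The passage from a height inequality to polynomial bounds follows the pattern of \cite{AMZ26}. Implied constants now depend only on $n$ and $D$. We first show that the parametric units are independent in a strong sense, however the $a_j$ are clustered.

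\begin{lem}\label{lem:units}
Let $a_1=0,a_2,\dots,a_n\in\C$ have mutual distances at least $1$, let $|\mu|=1$, and let $A=\max|a_j|$ exceed a constant $A_0(n)$. Then the roots $\alpha_i$ of $f$ are distinct. For $e\in\R^n$, put $m=\max e_j-\min e_j$ and $L_i(e)=\sum_je_j\log|\alpha_i-a_j|$. Then $\sum_iL_i(e)=0$ and
\[
	m\log A\ll\max_iL_i(e)\ll m\log A.
\]
\end{lem}

\begin{proof}
Join $i$ and $j$ if $|a_i-a_j|\geq A/2$. If $|a_l|=A$, then $1$ and $l$ are joined, and every other index is joined to one of them. In particular, $\prod_{j\neq i}|a_i-a_j|\geq A/2$ for all $i$. By Rouch\'e's theorem on the circles $|X-a_i|=1/3$, we can label the roots so that $|\alpha_i-a_i|\ll1/A$.

We have $\prod_i|\alpha_i-a_j|=\prod_j|\alpha_i-a_j|=1$. Hence $\sum_iL_i(e)=0$, we may assume $\min e_j=0$, and
\[
	L_i(e)=\sum_{j\neq i}(e_j-e_i)\log|a_i-a_j|+O(m/A).
\]
This gives the upper bound. Moreover,
\[
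	-\sum_ie_iL_i(e)=\sum_{i<j}(e_i-e_j)^2\log|a_i-a_j|+O(m^2/A).
\]
Some joined pair has $|e_i-e_j|\geq m/3$, so the right-hand side is $\gg m^2\log A$. Since the $L_i(e)$ sum to zero, the lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thue}]
Put $\gamma_i=\prod_j(\alpha_i-a_j)^{e_j}$ and $h_u=h(u_1:\dots:u_n)$. We may assume $\min e_j=0$, and we set $m=\max e_j$. For large $h(a)$, Lemma~\ref{lem:units} applies at some complex embedding, so the $\alpha_i$ are distinct. By Lagrange interpolation,
\[
	h(g)\ll(m+1)h(a)+h_u.
\]
Thus it suffices to prove $mh(a)\ll h(a)+h_u$, and we may assume $m\geq1$.

Let $b=(\alpha_i-a_j)_{i,j}\in\Gm^{n^2}$, so that $h(b)\ll h(a)$. Consider the variety $B$ defined by
\[
	Y_{ij}=Y_{i1}-(Y_{11}-Y_{1j}),\qquad\prod_jY_{ij}=-\mu,
\]
and by the condition that $(Y_{11}-Y_{1j})_{j\geq2}$ lies on the given variety. It contains $b$ and has dimension at most $N$. The point $x=(\gamma_i/\gamma_n)_{i<n}$ equals $\phi(b)$ for some $\phi$ with $|\phi|\leq m$. It lies on the intersection $V$ of $\Gm^{n-1}\subset\mathbb P^{n-1}$ with the linear space
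\[
	\{(G(\alpha_1)/u_1:\dots:G(\alpha_n)/u_n):\deg G<\ell\}.
\]
The linear equations of $V$ have height $\ll h(a)+h_u$.

We check that $V^{(N)}=V$. Let $Z\subset V$ be an irreducible curve. For a point $P$ on the normalization of its projective closure, let $o_P\in\Z^n$ be the vector of vanishing orders of the $n$ coordinates. Each $o_P$ has at most $\ell-1$ nonzero entries, and $\sum_Po_P$ is a positive multiple of $(1,\dots,1)$. Hence the $o_P$ span a space of dimension at least $n/(\ell-1)>N+1$. A homogeneous monomial of degree $0$ is constant on $Z$ only if its exponent vector is orthogonal to all $o_P$. So every coset containing $Z$ has dimension greater than $N$.

We can therefore apply Theorem~\ref{thm:main} with $H\ll1+\delta h(a)+(h(a)+h_u)/m$ and obtain
\begin{equation}\label{eq:thue-upper}
	h(x)\leq c_5\eps mh(a)+C(\eps)\bigl(m+\delta mh(a)+h(a)+h_u\bigr).
\end{equation}

On the other hand, the $\gamma_i$ are units, and their product is a root of unity. Thus $h(\gamma_1:\dots:\gamma_n)$ is the average of the nonnegative numbers $\max_i\log|\sigma\gamma_i|$ over all complex embeddings $\sigma$. We apply Lemma~\ref{lem:units} to each $\sigma$ with $\max_j|\sigma a_j|>A_0$, which gives
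\[
	h(x)\geq h(\gamma_1:\dots:\gamma_n)\gg m\bigl(h(a)/n-\log A_0\bigr)\gg mh(a).
\]
In \eqref{eq:thue-upper} we first choose $\eps$ small, then $\delta$ small, and finally $h(a)$ large. Comparing the two bounds yields $mh(a)\ll h(a)+h_u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:imag}]
Distinct elements of $\cO$ have distance at least $1$. Hence $a$ is separated, and we have $\log A\leq h(a)\leq n\log A$. Put $g=\sum_jx_jX^j$.

By Lemma~\ref{lem:units}, the map $e\mapsto(L_i(e))_i$ sends $\R^n$ onto the hyperplane of vectors with sum zero, and it has norm $\ll\log A$. Thus there is $e\in\Z^n$ such that the numbers $u_i=g(\alpha_i)\prod_j(\alpha_i-a_j)^{-e_j}$ satisfy
\[
	\log|u_i|\leq\tfrac1n\log|M|+O(\log A).
\]
The $u_i$ are algebraic integers, and they are permuted by all automorphisms of $\Qb$ that fix $\cO$. Every other automorphism differs from one of these by complex conjugation. Therefore $h(u_1:\dots:u_n)\ll\log(A|M|)$, and Theorem~\ref{thm:thue} gives $h(g)\ll\log(A|M|)$.

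Finally, the $n$-th power of the ideal $(x_0,\dots,x_{\ell-1})$ divides $M$. Hence
\[
	\log\max_j|x_j|\leq h(g)+\tfrac1n\log|M|\ll\log(A|M|). \qedhere
\]
\end{proof}

\end{document}
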